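\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{typearea}
\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{claim}[definition]{Claim}
\newtheorem{fact}[definition]{Fact}
\newcommand{\eps}{\varepsilon}
\newcommand{\Pd}{\mathsf{P}}
\newcommand{\Qd}{\mathsf{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mkG}{\mathfrak{G}}
\newcommand{\mkH}{\mathfrak{H}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\MIPns}{\mathrm{MIP}^{\mathrm{ns}}}
\newcommand{\TIME}{\mathrm{TIME}}
\newcommand{\SPACE}{\mathrm{SPACE}}
\newcommand{\PSPACE}{\mathrm{PSPACE}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\col}{col}
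\DeclareMathOperator{\poly}{poly}

\title{No-Signaling Proofs:\\ Constant Locality and Parallel Repetition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
  A verifier wants to check a deterministic computation of $T$ steps on
  an input of length~$n$ by looking at a few symbols of a proof. A
  cheating prover need not fix the proof in advance. It may answer any
  set of at most $k$ queries at random, provided that the distribution
  of the answers to a subset does not depend on the other queries. The
  number $k$ is called the locality. Kalai, Raz, and Rothblum (STOC
  2014) achieve soundness with $k=(\log T)^{O(1)}$, and it was open
  whether a constant suffices.

  We show that for all $\delta,\eta>0$ there is a constant $k$ for which
  two queries give soundness error~$\eta$, with a verifier running in
  time $\widetilde O(n+T^\delta)$. It follows that any unbounded number
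  of no-signaling provers can convince a polynomial time verifier of
  computations of superpolynomial length. As part of the proof we use
  Holenstein's correlated sampling to obtain a parallel repetition
  theorem for projection games against provers of locality~$k$.
\end{abstract}

\section{Introduction}

The power of one-round proof systems with no-signaling provers is
understood at the two extremes. Two provers give $\PSPACE$
\cite{IKM09,Ito10}, and polynomially many give $\mathrm{EXP}$
\cite{KRR14}. The number of provers corresponds to the locality of a
no-signaling proof. We study how small it can be in a proof system for
general deterministic computations.

\paragraph{Related Work}
Kalai, Raz, and Rothblum \cite{KRR14} verify time~$T$ with locality
$(\log T)^{O(1)}$. Chiesa, Manohar, and Shinkar \cite{CMS19} reduce the
number of queries to a constant, using a proof of exponential length,
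but their locality still grows with~$T$. Jahanara, Koroth, and Shinkar
\cite{JKS20} take up the problem of constant locality. They analyze a
parallel repetition of an exponentially long proof, under an unproven
hypothesis on the robustness of Sherali--Adams solutions. We know of no
earlier unconditional construction with constant locality.

Holden and Kalai \cite{HK20} ask what $k$ provers can do for
$2<k<\poly(n)$. They show that $O(\sqrt{\log n})$ provers give only
$\PSPACE$ if both errors are negligible, and they point out that their
theorem does not cover constant soundness error.

\paragraph{Parallel repetition}
Holenstein \cite{Hol09} simplified Raz's proof \cite{Raz98} of the
parallel repetition theorem. His main tool is correlated sampling:
players who hold similar distributions can use shared randomness to
draw the same sample. (The procedure also appears in \cite{KT02}.) He
also proved a repetition theorem for two no-signaling players, which is
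the case of locality two. For projection games, Rao \cite{Rao11} removed
the dependence on the alphabet, and Dinur and Steurer \cite{DS14} gave
an analytic proof. With three or more no-signaling players, repetition
works for games of full support \cite{BFS14,LW16}, but Holmgren and Yang
\cite{HY19} show that it can fail completely otherwise. The games in
this paper are far from having full support.

\paragraph{Contributions of this paper}
Our main result, Theorem~\ref{thm:main}, is a proof system for
deterministic time with two queries, constant locality, and arbitrarily
small constant soundness error. It needs no hypothesis.

For the question of \cite{HK20}, Corollary~\ref{cor:mip} shows that $k$
provers can verify time $n^{k^{\Omega(1)}}$, however slowly $k$ grows.
Hence no unbounded number of provers with constant soundness error stays
inside $\PSPACE$, unless all of $\mathrm{P}$ fits into one fixed
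polynomial space bound. With negligible error the same holds for
$k=\omega(\log n)$. For polynomial $k$ we get a short proof of the
characterization of $\mathrm{EXP}$ in \cite{KRR14}.

To reach two queries and small error we prove a parallel repetition
theorem for locality~$k$, that is, for the Sherali--Adams hierarchy
(Theorem~\ref{thm:pr}). At a fixed locality the value need not tend to
zero. We show that it can be made arbitrarily small by also raising the
locality by a factor which does not depend on the size of the game.

Our proofs have $2^{T^\delta}$ symbols of $T^\delta$ bits each. They are
thus shorter than the proofs in \cite{CMS19,JKS20}, but use a larger
alphabet. We make no claim about constant locality together with short
symbols or polynomial length.

\section{Notation and Basic Facts}
\subsection{No-Signaling Functions}

The statistical distance of two distributions is denoted by
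$\|\Pd-\Qd\|$, and $x_+:=\max(x,0)$.

\begin{definition}\label{def:ns}
  Let $\cQ$ and $\Sigma$ be finite sets. A \emph{$k$-no-signaling
    function} $F$ from $\cQ$ to $\Sigma$ consists of a distribution
  $\Pd_\cS$ over $\Sigma^\cS$ for every $\cS\subseteq\cQ$ with
  $|\cS|\le k$, such that $\Pd_{\cS'}$ is the marginal of $\Pd_\cS$
  whenever $\cS'\subseteq\cS$.
\end{definition}

We write $F(q)$ for the answer to~$q$. A procedure may make up to $k$
queries adaptively. Each new answer is then drawn conditioned on the
previous ones, and a repeated query gets the same answer again.

\begin{fact}\label{fact:ns}
  Let $F$ be $k$-no-signaling.
  \begin{enumerate}
  \item Conditioned on the answers to $\ell$ queries, $F$ is
    $(k-\ell)$-no-signaling.
  \item Suppose that each $F'(q')$ is computed from shared randomness
    and the answers of $F$ on at most $\ell$ points, which depend only
    on $q'$ and that randomness. Then $F'$ is
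    $\lfloor k/\ell\rfloor$-no-signaling.
  \item Suppose that a deterministic adaptive procedure makes at most
    $k$ queries, and that in every run these include a fixed set~$\cS$.
    Then the answers on $\cS$ have distribution $\Pd_\cS$.
  \end{enumerate}
\end{fact}
\begin{proof}
  The first two statements follow directly from the definition. For the
  third we use induction on~$k$. Let $q$ be the first query, and note
  that $|\cS\cup\{q\}|\le k$. Condition on $F(q)$. By the first
  statement and induction, the answers on $\cS\setminus\{q\}$ are
  distributed as $\Pd_{\cS\cup\{q\}}$ conditioned on $F(q)$. Now average
  over $F(q)$.
\end{proof}

\subsection{Games}

\begin{definition}
  A \emph{projection game} $\mkG$ consists of disjoint finite sets $\cX$
  and $\cY$, a distribution $\Pd_{XY}$ over $\cX\times\cY$, and partial
  maps $\rho_{xy}:\Sigma\to\Sigma$. For $k\ge2$, its \emph{value at
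    locality $k$} is
  \begin{align*}
    v_k(\mkG):=\max_F\Pr\bigl[\rho_{XY}(F(Y))=F(X)\bigr],
  \end{align*}
  where $F$ ranges over the $k$-no-signaling functions from $\cX\cup\cY$
  to~$\Sigma$. An equation involving an undefined value counts as false.
\end{definition}

The sequence $v_k$ is non-increasing. It starts with the two-player
no-signaling value $v_2$ and ends with the classical value. In the
product $\mkG\times\mkH$ the questions of the two games are chosen
independently and the maps are applied coordinatewise. The $m$-fold
product of $\mkG$ is~$\mkG^m$.

\begin{theorem}[Parallel Repetition at Locality $k$]\label{thm:pr}
  Let $\mkG$ be a projection game with $v_k(\mkG)\le1-\eps$, where
  $\eps>0$. For all integers $m,M\ge1$ and $K\ge(k+m)M^3$,
  \begin{align*}
    v_K(\mkG^m)\le\Bigl(1-\frac{\eps^2}{16}\Bigr)^{m/2}
    +\frac{7}{\eps\sqrt M}.
  \end{align*}
\end{theorem}

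An additive term which is inverse polynomial in $K$ cannot be avoided
(see Appendix~\ref{app:additive}).

In the next theorem, $C$ is an absolute constant. The constants hidden
in the $O$-notation may depend on the machine, here and below.

\begin{theorem}[Constant Locality]\label{thm:main}
  Let a deterministic Turing machine decide a language $\mathcal L$ in
  time $T=T(n)\ge\max(n,2)$. There is a verifier which, given
  $\xi\in\{0,1\}^n$, $T$, an integer $d\ge1$, and $\eta\in(0,\frac12]$,
  plays a projection game $\mkG_\xi$ with the following properties.
  \begin{enumerate}
  \item If $\xi\in\mathcal L$, an ordinary function wins $\mkG_\xi$ with
    probability~$1$.
  \item If $\xi\notin\mathcal L$, then $v_k(\mkG_\xi)\le\eta$ for some
    $k=O((d/\eta)^C)$ which does not depend on $\xi$, $n$, or~$T$.
  \item Let $\ell:=(d\log T\log\frac1\eta)^C$. Questions and answers
    have $O(T^{1/d}\ell)$ bits, and the verifier runs in time
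    $O((n+T^{1/d})\ell)$. The distribution of the questions depends on
    $\xi$ only through~$n$.
  \end{enumerate}
\end{theorem}

A strategy of $k$ provers is no-signaling if, for all tuples of
questions, the joint distribution of the answers of any subset of the
provers depends only on the questions to this subset. Let $\MIPns(k,s)$
be the class of languages with a one-round $k$-prover proof system which
has a polynomial time verifier, perfect completeness, and soundness
error at most $s$ against such strategies.

\begin{corollary}\label{cor:mip}
  There is a constant $c>0$ such that the following holds for every
  polynomially bounded $k=k(n)$ which is computable in time $\poly(n)$
  and tends to infinity.
  \begin{enumerate}
  \item $\TIME(n^{\lfloor k^c\rfloor})\subseteq\MIPns(k,\frac12)$. The
    verifier uses the answers of only two provers.
  \item If $k=\omega(\log n)$, then
    $\TIME(n^{e(n)})\subseteq\MIPns(k,n^{-\omega(1)})$ for some function
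    $e$ which is computable in time $\poly(n)$ and tends to infinity.
  \item If one of these $\MIPns$ classes is contained in $\PSPACE$, then
    $\mathrm{P}\subseteq\SPACE(n^{a})$ for some constant~$a$.
  \end{enumerate}
\end{corollary}

Some assumption is needed in the third statement, since
$\PSPACE=\mathrm{EXP}$ has not been ruled out. For comparison, the best
known general simulation of time $t$ uses space $O(\sqrt{t\log t})$
\cite{Wil25}.

\section{Proof Sketch}

We first construct a verifier with $O(d^2)$ queries which rejects with
probability $\Omega(1/d^2)$. We then turn it into a projection game and
repeat this game in parallel.

\paragraph{Decoding a Repeated Game}
Following \cite{DS14}, we bound the value of $\mkG\times\mkH$ in terms
of the value of~$\mkH$. Given a good strategy for the product, we answer
a question $y$ of $\mkG$ by pairing it with sampled questions of~$\mkH$.
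The answers to the $\mkH$-parts give a distribution which depends
on~$y$. For questions which are compared by the verifier these
distributions are close, so correlated sampling lets the players select
the same element. The answer to $y$ is read off from there.

A no-signaling function has no table of values from which this
distribution could be computed, so we use empirical frequencies. The
difficulty is that their total mass may fluctuate: the function could be
very good in a few runs and useless in the rest. We exclude this by
comparing with the value of $\mkH$ at a \emph{smaller} locality. That
value also bounds every conditioned version of the function, and a
martingale argument then controls the mass.

\paragraph{Embedding the Tests}
For the basic verifier, an induction over the $T$ steps of the
computation would lose the error of a test $T$ times. Instead, the
analysis searches adaptively for \emph{one} step at which the proof
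turns from correct to incorrect. This is the bisection of Feige and
Kilian \cite{FK97}, with $d$ rounds and branching $T^{1/d}$. The
verifier itself is not adaptive.

The search conditions on earlier answers, and it could lead to a place
where the tests always fail. As in Holenstein's proof, we handle the
conditioning by embedding a fresh instance of the original experiment
into the conditioned one. Every point is read through a random line, as
in \cite{BF90}. Each check we need then follows from $O(d)$ tests, and
each of these tests on its own is distributed exactly as in the
verifier's experiment. The proof is encoded by polynomials of degree
$O(d)$ in $T^{O(1/d)}$ variables, so the number of queries depends only
on~$d$.

\section{Decoding by Correlated Sampling}

We use correlated sampling in the following form. The sampler is the one
of \cite{Hol09}. Its combination with the Hellinger affinity goes back
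to \cite{BHHRRS08}.

\begin{lemma}\label{lem:cs}
  Let $\cS$ be a finite set. Using one source of shared randomness, one
  can assign to each distribution $\Pd$ over $\cS$ an element
  $Z_\Pd\in\cS$ such that for all $\Pd,\Qd$ and all $s:\cS\to[0,1]$,
  \begin{align*}
    \sum_z\Pr[Z_\Pd=Z_\Qd=z]\,s(z)\ge1-4\sqrt{1-\theta},
    \qquad\text{where }\theta:=\sum_z\sqrt{\Pd(z)\Qd(z)}\,s(z).
  \end{align*}
\end{lemma}
\begin{proof}
  Draw independent uniform pairs $(z_i,h_i)\in\cS\times[0,1]$, and let
  $Z_\Pd$ be the first $z_i$ with $h_i<\Pd(z_i)$. Put
  $\delta:=\|\Pd-\Qd\|$. By looking at the first pair with
  $h_i<\max(\Pd(z_i),\Qd(z_i))$ we get
  \begin{align*}
    \Pr[Z_\Pd=Z_\Qd=z]\ge\frac{\min(\Pd(z),\Qd(z))}{1+\delta}.
  \end{align*}
  Let $\beta:=\sum_z\sqrt{\Pd(z)\Qd(z)}$, so that $\theta\le\beta\le1$.
  The numbers $\sqrt{\Pd(z)\Qd(z)}-\min(\Pd(z),\Qd(z))$ are non-negative
  and sum to $\beta-1+\delta\le\delta$. The sum in the lemma is therefore
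  at least $(\theta-\delta)/(1+\delta)\ge\theta-2\delta$. By
  Cauchy--Schwarz, $\delta\le\sqrt{1-\beta^2}\le\sqrt{2(1-\theta)}$, and
  the bound follows from $1+2\sqrt2\le4$.
\end{proof}

As in \cite{DS14}, it is convenient to symmetrize the game. Choose $X$,
and then $Y$ and $Y'$ independently according to $\Pd_{Y|X}$. The
answers \emph{collide} if $\rho_{XY}(F(Y))=\rho_{XY'}(F(Y'))$. Let
$\col_k(\mkG)$ be the maximal probability of a collision over all
$k$-no-signaling functions on~$\cY$.

\begin{lemma}\label{lem:col}
  For $k\ge2$ we have $\col_k(\mkG)\le v_k(\mkG)$ and
  $v_k(\mkG)^2\le\col_k(\mkG)+\frac1{k-1}$.
\end{lemma}
\begin{proof}
  Given $F$ on $\cY$, use shared randomness to choose $y_x$ according to
  $\Pd_{Y|X=x}$ for each~$x$. Answer $x$ with $\rho_{xy_x}(F(y_x))$, or
  arbitrarily if this is undefined. By Fact~\ref{fact:ns} this proves
  the first inequality.

  For the second, take an optimal $F$ on $\cX\cup\cY$. Query $X$ and
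  $k-1$ independent samples $Y_i$ from $\Pd_{Y|X}$. Let $Z$ be the
  fraction of indices with $\rho_{XY_i}(F(Y_i))=F(X)$. Then
  $\E[Z]=v_k(\mkG)$. Any two such indices give a collision, so
  $\E[Z^2]\le\col_k(\mkG)+\frac1{k-1}$.
\end{proof}

The next lemma is the main step towards Theorem~\ref{thm:pr}.

\begin{lemma}\label{lem:step}
  Let $k,K\ge2$ and $M\ge1$ be integers with $K+M^3\ge kM^3$. If
  $\col_k(\mkG)\le1-\eps$, then for every projection game $\mkH$,
  \begin{align*}
    \col_{K+M^3}(\mkG\times\mkH)\le
    \Bigl(1-\frac{\eps^2}{16}\Bigr)\col_K(\mkH)+\frac3M.
  \end{align*}
\end{lemma}
\begin{proof}
  Let $F$ be a $(K+M^3)$-no-signaling function for $\mkG\times\mkH$ with
  collision probability~$\gamma$. Put $R:=M^2$ and
  $c:=\col_K(\mkH)+\frac1M$.

  We define a function $F'$ for $\mkG$. For each $r\le R$, the shared
  randomness contains an $\cX$-question $x_r$ of $\mkH$, and
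  $\cY$-questions $w_{r,1},\ldots,w_{r,M}$ of $\mkH$ drawn independently
  given~$x_r$. To answer $y$, query all $M^3$ points $(y,w_{r,i})$. Let
  $(b_{r,i},b'_{r,i})$ be the answers, and let $\alpha_{r,i}$ be the
  image of $b'_{r,i}$ under the map of $\mkH$ for $(x_r,w_{r,i})$, if it
  is defined. Set
  \begin{align*}
    f_y(r,\alpha):=\frac{|\{i:\alpha_{r,i}=\alpha\}|}{M},\qquad
    Z_y:=\frac1R\sum_{r,\alpha}f_y(r,\alpha)^2,\qquad
    \Pd_y(r,\alpha):=\frac{f_y(r,\alpha)^2}{RZ_y}.
  \end{align*}
  Select $(r,\alpha)$ by applying Lemma~\ref{lem:cs} to~$\Pd_y$. Then
  choose $i$ uniformly with $\alpha_{r,i}=\alpha$, using separate
  randomness for each~$y$, and answer $b_{r,i}$. If $Z_y=0$, answer
  arbitrarily. By Fact~\ref{fact:ns}, $F'$ is $k$-no-signaling.

  Choose $(x,y,y')$ as in the collision experiment for $\mkG$, and make
  the queries for $y$ and~$y'$. Let $A$ be the fraction of triples
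  $(r,i,i')$ for which the answers to $(y,w_{r,i})$ and $(y',w_{r,i'})$
  collide in $\mkG\times\mkH$ with respect to $(x,x_r)$. For $i\ne i'$
  this is the collision experiment of the product, so
  \begin{align}\label{eq:A}
    \E[A]\ge\gamma-\tfrac1M.
  \end{align}
  Let $s(r,\alpha)$ be the probability that the final answers collide in
  $\mkG$ if $(r,\alpha)$ is selected for both $y$ and $y'$ and the two
  indices are chosen independently. We set $s(r,\alpha):=0$ if one of
  the two frequencies vanishes. Then
  \begin{align*}
    A=\frac1R\sum_{r,\alpha}f_y(r,\alpha)f_{y'}(r,\alpha)s(r,\alpha)
    =\theta\sqrt{Z_yZ_{y'}},\qquad
    \theta:=\sum_{r,\alpha}\sqrt{\Pd_y(r,\alpha)\Pd_{y'}(r,\alpha)}\,
    s(r,\alpha),
  \end{align*}
  with $\theta:=0$ if $Z_yZ_{y'}=0$. By Lemma~\ref{lem:cs}, given the
  samples and the answers of $F$, the answers of $F'$ collide with
  probability at least $1-4\sqrt{1-\theta}$. (If $y=y'$ the two indices
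  are equal, which can only increase this probability.) Since
  $\col_k(\mkG)\le1-\eps$, Jensen's inequality gives
  \begin{align}\label{eq:theta}
    \E[\theta]\le1-\frac{\eps^2}{16}.
  \end{align}

  It remains to control $Z_y$. Its distribution is the same whether or
  not the queries for $y'$ are made. Fix $y$, and reveal the samples and
  answers for $r=1,\ldots,R$ in this order. Before round~$r$ fewer than
  $M^3$ queries have been made. Conditioned on them, the second
  component of $F(y,\cdot)$ is a $K$-no-signaling function for~$\mkH$.
  The number $Z_{y,r}:=\sum_\alpha f_y(r,\alpha)^2\in[0,1]$ is the
  fraction of pairs $(i,i')$ on which this function collides, and so its
  conditional expectation is at most~$c$. The differences between the
  $Z_{y,r}$ and their conditional expectations are orthogonal and
  bounded by one. Hence
  \begin{align}\label{eq:Z}
    \E[(Z_y-c)_+]\le\frac1{\sqrt R}=\frac1M.
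  \end{align}
  Finally, because $0\le\theta\le1$,
  \begin{align*}
    A\le\theta\,\frac{Z_y+Z_{y'}}2
    \le\theta c+\frac{(Z_y-c)_++(Z_{y'}-c)_+}2.
  \end{align*}
  Taking expectations and inserting \eqref{eq:A}, \eqref{eq:theta}, and
  \eqref{eq:Z} yields $\gamma\le(1-\frac{\eps^2}{16})c+\frac2M$.
\end{proof}

\section{Parallel Repetition Theorem}

\begin{proof}[Proof (of Theorem~\ref{thm:pr})]
  Let $\lambda:=1-\eps^2/16$ and $c_j:=\col_{(k+j)M^3}(\mkG^j)$. By
  Lemma~\ref{lem:col} we have $\col_k(\mkG)\le1-\eps$, and in particular
  $c_1\le\lambda$. Lemma~\ref{lem:step} with $\mkH=\mkG^{j-1}$ gives
  $c_j\le\lambda c_{j-1}+3/M$. Therefore
  \begin{align*}
    c_m\le\lambda^m+\frac{3}{(1-\lambda)M}=\lambda^m+\frac{48}{\eps^2M}.
  \end{align*}
  Since $K-1\ge M$, Lemma~\ref{lem:col} implies
  $v_K(\mkG^m)^2\le\lambda^m+49/(\eps^2M)$. Now take square roots.
\end{proof}

\section{Embedding Tests into Adaptive Experiments}\label{sec:embed}

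Let $\F$ be a finite field and $\cV$ a finite-dimensional vector space
over~$\F$. In this section the questions are points of $\cV$ and the
answers are vectors over~$\F$. Fix integers $D\le\Delta$ and distinct
non-zero elements $a_1,\ldots,a_{\Delta+1}\in\F$. Let
$\mu_1,\ldots,\mu_{D+1}$ be the coefficients for which
$g(0)=\sum_i\mu_ig(a_i)$ holds for all polynomials $g$ of degree at
most~$D$. To \emph{read} $F$ at $p\in\cV$ with \emph{mask} $w\in\cV$
means to compute
\begin{align*}
  \sum_{i=1}^{D+1}\mu_iF(p+a_iw).
\end{align*}
If $F$ is a polynomial map of degree at most $D$, the result is $F(p)$.

\begin{definition}
  A \emph{rule} consists of a vector space $\cZ$, linear maps
  $L_1,\ldots,L_c:\cZ\to\cV$ with $c\le3$, and a polynomial map
  $\Phi(z,g_1,\ldots,g_c)$. We require that
  $a\mapsto\Phi(z+az',g_1(a),\ldots,g_c(a))$ has degree at most $\Delta$
  for all $z,z'\in\cZ$ and all polynomial curves $g_\nu$ of degree at
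  most~$D$. Answers $g_1,\ldots,g_c$ \emph{satisfy the rule at $z$} if
  $\Phi(z,g_1,\ldots,g_c)=0$.
\end{definition}

We use two kinds of tests.
\begin{itemize}
\item The \emph{line test} chooses $x,x'\in\cV$ uniformly and queries
  $x+ax'$ for $a\in\{0,a_1,\ldots,a_{\Delta+1}\}$. It checks that the
  answers agree with a polynomial in $a$ of degree at most~$D$.
\item The \emph{test of a rule} chooses $z\in\cZ$ uniformly and reads
  $F$ at $L_1z,\ldots,L_cz$ with independent uniform masks. It checks
  that the results satisfy the rule at~$z$.
\end{itemize}

The following lemma shows that a rule which holds at a random $z$ also
holds at an adaptively chosen one, even for reads which were made before
$z$ was known. The proof uses the grid argument of Rubinfeld and Sudan
\cite{RS96}, versions of which were applied to no-signaling functions in
\cite{KRR14,CMS19}.

\begin{lemma}\label{lem:embed}
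  Let $F$ be $k$-no-signaling, and assume that it fails the line test
  and the test of a given rule with probability at most $\eps$ each.
  Consider a randomized procedure which performs $J$ reads. Each point
  may depend on everything seen before, and each mask is fresh and
  uniform. Fix distinct indices $j_1,\ldots,j_c\le J$, and assume that
  every run ends with some $z\in\cZ$ such that read number $j_\nu$ was
  made at $L_\nu z$ for all~$\nu$.

  If $k\ge(J+3(\Delta+1))(D+1)$, then the results of these $c$ reads
  satisfy the rule at $z$, except with probability at most
  $4(\Delta+1)\eps$.
\end{lemma}
\begin{proof}
  Let $w_\nu$ be the mask of read number~$j_\nu$. After the procedure
  ends, choose $z'\in\cZ$ and $w'_1,\ldots,w'_c\in\cV$ uniformly, and
  query
  \begin{align*}
    x_{\nu,i}(a):=L_\nu(z+az')+a_i(w_\nu+aw'_\nu)
  \end{align*}
  for $\nu\le c$, $i\le D+1$, and $a\in\{a_1,\ldots,a_{\Delta+1}\}$. The
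  points $x_{\nu,i}(0)$ have been queried already. In total there are at
  most $k$ queries.

  Fix one of the non-zero values~$a$. The points $x_{\nu,i}(a)$ are the
  queries of the test of the rule, with parameter $z+az'$ and masks
  $w_\nu+aw'_\nu$. These are uniform and independent of the run of the
  procedure. We may thus draw them at the very beginning, and solve for
  $z'$ and $w'_\nu$ at the end. Once all coins are fixed, the queries of
  the test then form a fixed set. By the third part of
  Fact~\ref{fact:ns}, this test fails with probability at most~$\eps$.

  Next, fix $\nu$ and~$i$. The points $x_{\nu,i}(a)$, including $a=0$,
  are the queries of the line test with
  \begin{align*}
    x=L_\nu z+a_iw_\nu,\qquad x'=L_\nu z'+a_iw'_\nu.
  \end{align*}
  We generate the same experiment in a different way. First draw $x$ and
  $x'$ uniformly. When the procedure asks for read number $j_\nu$ at a
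  point~$p$, use the mask $w_\nu:=(x-p)/a_i$. It is uniform given the
  past, because $x$ has not been used before. At the end, draw $z'$ and
  set $w'_\nu:=(x'-L_\nu z')/a_i$, which is again uniform given the past.
  Since $p=L_\nu z$, the line is the one given by $x$ and~$x'$. By
  Fact~\ref{fact:ns}, this test also fails with probability at
  most~$\eps$.

  There are at most $(\Delta+1)+3(D+1)\le4(\Delta+1)$ tests. Suppose
  that all of them pass. Let $g_{\nu,i}$ be the polynomial of degree at
  most $D$ given by the line test for $(\nu,i)$, and put
  $g_\nu:=\sum_i\mu_ig_{\nu,i}$. Then $g_\nu(0)$ is the result of read
  number~$j_\nu$. The polynomial $\Phi(z+az',g_1(a),\ldots,g_c(a))$ has
  degree at most $\Delta$ and vanishes at $a_1,\ldots,a_{\Delta+1}$. So
  it also vanishes at $a=0$.
\end{proof}

\section{A Proof System for Deterministic Time}

We convert the given machine into a one-tape machine with running time
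$T_1=O(T^2)$. We arrange that on acceptance it ends in one fixed
configuration, in which all cells except cell $0$ are blank, and that it
stays in its last configuration forever. Fix $d\ge1$, and let
$b:=\max(2,\lceil T_1^{1/d}\rceil)$.

\begin{lemma}\label{lem:base}
  There is a verifier which makes $q=O(d^2)$ non-adaptive queries and
  has the following properties, for some $k_0=O(d^2)$ with $k_0>q$.
  \begin{enumerate}
  \item If $\xi\in\mathcal L$, it accepts some ordinary function with
    probability~$1$.
  \item If $\xi\notin\mathcal L$, it rejects every $k_0$-no-signaling
    function with probability $\Omega(1/d^2)$.
  \item Its random string, queries, and answers have $\poly(b,d)$ bits,
    and it runs in time $n\poly(d,\log T)+\poly(b,d)$. The queries
    depend on $\xi$ only through~$n$.
  \end{enumerate}
  The degrees of these polynomials are absolute constants.
\end{lemma}

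The rest of this section proves the lemma.

\paragraph{The Encoding}
Let $p_1,\ldots,p_d$ be the first $d$ primes above $3b$. They have size
$\poly(b,d)$, and their product $P$ exceeds $3T_1$. We let the machine
run on a cyclic tape indexed by $\mathbb Z_P$. Let $W(t,s)$ be the
content of cell $s$ at time $t\in\{0,\ldots,b^d\}$, including the state
if the head is there. It lies in a fixed alphabet~$\Gamma$, and
\begin{align}\label{eq:local}
  W(t+1,s)=\varphi\bigl(W(t,s-1),W(t,s),W(t,s+1)\bigr)
\end{align}
for a fixed map~$\varphi$. Put $\kappa:=3|\Gamma|$, $D:=2\kappa d$, and
$\Delta:=\kappa D$. Let $\F$ be a field of characteristic two with
$|\F|\ge\max(\Delta+2,8db^dP)$ whose elements have $O(d\log(bd))$ bits.
We identify $\Gamma$ with a subset of $\F$, with the blank as~$0$, and
extend $\varphi$ to a polynomial of degree at most~$\kappa$.

A point of $\cV$ is a tuple $u=(\tau;\sigma)$ of $2d$ \emph{blocks}. The
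time blocks are $\tau_1,\ldots,\tau_d\in\F^b$, and the position blocks
are $\sigma_j\in\F^{p_j}$ for $j\le d$. Coordinates within a block are
numbered from~$0$, and $e_i$ denotes a unit vector. We write
$u[B\leftarrow\omega]$ for $u$ with the block $B$ replaced by~$\omega$.

A time $t=\sum_jt_jb^{d-j}<b^d$ is encoded as
$[t]:=(e_{t_1},\ldots,e_{t_d})$, and a position as
$[s]:=(e_{s\bmod p_1},\ldots,e_{s\bmod p_d})$. By the Chinese remainder
theorem, every tuple of unit vectors has the form $([t];[s])$. Let $S$
be the linear map on $\cV$ which rotates every position block by one
step, so that $S([t];[s])=([t];[s+1])$.

The configuration at time $t$ is encoded by the polynomial
\begin{align*}
  C_t(\sigma):=\sum_{s\in\mathbb Z_P}W(t,s)
  \prod_{j=1}^d\sigma_{j,\,s\bmod p_j}.
\end{align*}
Let $C_{\mathrm{acc}}$ be the corresponding polynomial for the accepting
configuration. The verifier can evaluate $C_0$ and $C_{\mathrm{acc}}$
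with $O(nd)$ field operations. For $0\le j\le d$ and $\beta\in\{0,1\}$
we define
\begin{align*}
  f_j^\beta(u):=\sum_{t_1,\ldots,t_j=0}^{b-1}
  \tau_{1,t_1}\cdots\tau_{j,t_j}\;
  C_{t_1b^{d-1}+\dots+t_jb^{d-j}+\beta b^{d-j}}(\sigma).
\end{align*}
Thus $f_j^0$ and $f_j^1$ describe the two ends of a time interval of
length $b^{d-j}$. In particular $f_0^0=C_0$, $f_0^1=C_{b^d}$, and
$f_d^\beta([t];[s])=W(t+\beta,s)$. The polynomial $f_j^\beta$ is linear
in each of $\tau_1,\ldots,\tau_j,\sigma_1,\ldots,\sigma_d$. For such a
block $B$, let $\nabla_Bf_j^\beta$ be the vector of partial derivatives
with respect to the variables in~$B$.

Equation \eqref{eq:local} only speaks about tuples of unit vectors. We
turn it into an identity on all of $\cV$, in the manner of \cite{BS08}.
Let $\{\zeta_\alpha\}$ be the list of the polynomials
$u_{B,i}u_{B,i'}$ for $i\ne i'$, $u_{B,i}^2-u_{B,i}$, and
$\sum_iu_{B,i}-1$, over all blocks~$B$.

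\begin{claim}\label{claim:ideal}
  There are polynomials $g_\alpha$ of degree at most $D$ such that for
  all $u\in\cV$,
  \begin{align}\label{eq:step}
    f_d^1(u)-\varphi\bigl(f_d^0(S^{-1}u),f_d^0(u),f_d^0(Su)\bigr)
    =\sum_\alpha g_\alpha(u)\zeta_\alpha(u).
  \end{align}
\end{claim}
\begin{proof}
  The left hand side has degree at most $D$, and by \eqref{eq:local} it
  vanishes on all tuples of unit vectors. Subtracting multiples of the
  first two kinds of $\zeta_\alpha$, we reduce it until each monomial has
  at most one variable from each block. Using the third kind, we then
  multiply each monomial by $\sum_iu_{B,i}$ for every block $B$ it
  misses. No degree above $\max(D,2d)=D$ occurs. In the remainder each
  monomial has exactly one variable from each block, so its coefficients
  are its values on the tuples of unit vectors. It is therefore zero.
\end{proof}

Let $\pi(u)$ be the vector of the values at $u$ of all $f_j^\beta$, all
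their gradients $\nabla_Bf_j^\beta$, and all~$g_\alpha$. It has
$\poly(b,d)$ entries, each of degree at most~$D$. Note that $\pi$ is
defined from the true computation whether or not this accepts.

\paragraph{The Verifier}
We state the rules as equations between entries of $\pi$ at different
points. In each case, $\Phi$ is the vector of the differences of the two
sides, where the entries are taken from the answers for these points.

\begin{description}
\item[Interval rule.] The parameter is $u$, and the only point is~$u$.
  The equations are
  \begin{align}\label{eq:ends}
    f_0^0(u)=C_0(\sigma),\qquad f_0^1(u)=C_{\mathrm{acc}}(\sigma),
  \end{align}
  and, for $1\le j\le d$, with
  $\ell^\beta:=\nabla_{\tau_j}f_j^\beta(u)\in\F^b$,
  \begin{align}\label{eq:chain}
    \ell^0_0=f_{j-1}^0(u),\qquad
    \ell^0_{i+1}=\ell^1_i\quad(0\le i<b-1),\qquad
    \ell^1_{b-1}=f_{j-1}^1(u).
  \end{align}
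\item[Block rule for $B$.] The parameter is $(u,\omega)$, and the points
  are $u$ and $u[B\leftarrow\omega]$. The equations are
  \begin{align}\label{eq:block}
    f(u)=\langle\nabla_Bf(u),u_B\rangle,\qquad
    f(u[B\leftarrow\omega])=\langle\nabla_Bf(u),\omega\rangle,
  \end{align}
  for $f\in\{f_j^0,f_j^1\}$ if $B=\tau_j$, and for $f\in\{f_d^0,f_d^1\}$
  if $B$ is a position block.
\item[Step rule.] The parameter is $u$, the points are $S^{-1}u$, $u$,
  and $Su$, and the equation is \eqref{eq:step}.
\end{description}

On curves of degree $D$ these equations have degree at most
$\max(\kappa D,D+2)=\Delta$, as required of a rule. The verifier
performs the line test and the tests of all $2d+2$ rules, and accepts if
all of them pass. This takes $q=O(d^2)$ queries and meets the stated
resource bounds.

The map $\pi$ satisfies all the equations, with the possible exception
of the second one in \eqref{eq:ends}. That one holds if
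$\xi\in\mathcal L$, which proves completeness.

\paragraph{Soundness}
Let $\xi\notin\mathcal L$, and put $k_0:=(5d+3(\Delta+1))(D+1)$, which
exceeds~$q$. Let $F$ be $k_0$-no-signaling and rejected with
probability~$\eps$. Then it fails each single test with probability at
most~$\eps$.

We call an entry of the result of a read at $u$ \emph{right} if it
equals the corresponding entry of $\pi(u)$, and \emph{wrong} otherwise.
A vector is wrong if one of its entries is. Consider the following
procedure, in which every read uses a fresh mask.
\begin{enumerate}
\item Choose position blocks $r=(r_1,\ldots,r_d)$ uniformly, and read at
  $u_0:=(0;r)$.
\item For $j=1,\ldots,d$, let $t_j$ be the first index at which
  $\nabla_{\tau_j}f_j^1$ was wrong in the read at $u_{j-1}$, or $0$ if
  there is none. Read at $u_j:=u_{j-1}[\tau_j\leftarrow e_{t_j}]$. This
  ends at a point $u_d=([t];r)$.
\item For $j=1,\ldots,d$, let $s_j$ be the first index at which
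  $\nabla_{\sigma_j}f_d^1$ was wrong in the read at $u_{d+j-1}$, or $0$
  if there is none. Read at
  $u_{d+j}:=u_{d+j-1}[\sigma_j\leftarrow e_{s_j}]$. This ends at a point
  $u_{2d}=([t];[s])$.
\item For $h\in\{-1,0,1\}$, let $u_{h,0}:=([t];[s+h])$ and
  $u_{h,j}:=u_{h,j-1}[\sigma_j\leftarrow r_j]$ for $j=1,\ldots,d$. Read
  at all these points, except that for $u_{0,0}=u_{2d}$ and for
  $u_{h,d}=u_d$ we reuse the earlier reads.
\end{enumerate}
These are $5d$ reads. We apply Lemma~\ref{lem:embed}, separately each
time, to
\begin{itemize}
\item the interval rule at $u_0,\ldots,u_{d-1}$,
\item the appropriate block rule on each pair $(u_{j-1},u_j)$ for
  $j\le2d$, and on each pair $(u_{h,j-1},u_{h,j})$,
\item the step rule on $(u_{-1,0},u_{0,0},u_{1,0})$.
\end{itemize}
There are $6d+1\le7d$ such checks. So all of them hold, except with
probability at most $28d(\Delta+1)\eps$.

We need to exclude two more events. Let $E_0$ be the event that
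$C_{\mathrm{acc}}(r)=C_{b^d}(r)$. These are distinct polynomials of
degree at most~$d$, so $\Pr[E_0]\le d/|\F|$. Let $E_1$ be the event that
for some $h$ and $j$, the vector $\nabla_{\sigma_j}f_d^0$ in the read at
$u_{h,j-1}$ is wrong, but its inner product with $r_j$ has the true
value.

\begin{claim}\label{claim:E1}
  $\Pr[E_1]\le3db^dP/|\F|$.
\end{claim}
\begin{proof}
  Fix $h$, $j$, and candidates $t^*,s^*$ for $t,s$. Draw $r$ and all
  masks in advance, and let $w$ be the mask of the read at $u_{h,j-1}$.
  Let $u^*$ be the value which $u_{h,j-1}$ takes if $(t,s)=(t^*,s^*)$.
  It depends on $r_1,\ldots,r_{j-1}$, but not on~$r_j$.

  Extend the procedure by a read at $u^*$ with mask~$w$. The number of
  queries stays below~$k_0$. If $(t,s)=(t^*,s^*)$, the new read repeats
  the one at $u_{h,j-1}$. Given the coins, its queries form a fixed set
  which does not depend on~$r_j$. By Fact~\ref{fact:ns}, the pair formed
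  by $u^*$ and the result of the new read is independent of~$r_j$. The
  error in the gradient is thus non-zero and orthogonal to $r_j$ with
  probability at most $1/|\F|$. Now sum over $h$, $j$, $t^*$, and~$s^*$.
\end{proof}

By the choice of $\F$ we have $\Pr[E_0\lor E_1]\le\frac12$. Assume that
all checks hold and that neither event occurs. We derive a
contradiction.

By \eqref{eq:ends}, in the read at $u_0$ the entry $f_0^0$ is right and
$f_0^1$ is wrong. Suppose that $f_{j-1}^0$ is right and $f_{j-1}^1$ is
wrong at $u_{j-1}$. Both this read and $\pi$ satisfy \eqref{eq:chain}.
Hence $\ell^0_0$ is right and $\ell^1_{b-1}$ is wrong. Since $t_j$ is
the first wrong index of $\ell^1$, the entry $\ell^0_{t_j}$ is right. By
\eqref{eq:block}, $f_j^0$ is right and $f_j^1$ is wrong at~$u_j$. By
induction,
\begin{align}\label{eq:boundary}
  f_d^0\text{ is right and }f_d^1\text{ is wrong in the read at }u_d.
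\end{align}

If $f_d^1$ is wrong at $u_{d+j-1}$, the first equation in
\eqref{eq:block} shows that $\nabla_{\sigma_j}f_d^1$ is wrong there. The
second one then shows that $f_d^1$ is wrong at $u_{d+j}$. So $f_d^1$ is
wrong at $u_{2d}=([t];[s])$. All $\zeta_\alpha$ vanish at this point.
The step rule and \eqref{eq:local} therefore imply that $f_d^0$ is wrong
at $u_{h,0}$ for some~$h$.

If $f_d^0$ is wrong at $u_{h,j-1}$, then so is $\nabla_{\sigma_j}f_d^0$.
As $E_1$ does not occur, \eqref{eq:block} shows that $f_d^0$ is wrong at
$u_{h,j}$. For $j=d$ this contradicts \eqref{eq:boundary}.

We conclude that $28d(\Delta+1)\eps\ge\frac12$. Since $\Delta=O(d)$,
this proves Lemma~\ref{lem:base}.\qed

\section{Two Queries and Few Provers}

\begin{proof}[Proof (of Theorem~\ref{thm:main})]
  We first turn the verifier of Lemma~\ref{lem:base} into a projection
  game $\mkG$ in the standard way. The question $y$ is its random
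  string, and $x$ is a uniform element of the set of points queried
  on~$y$. The answer to $y$ is an assignment to this set. The map
  $\rho_{xy}$ returns the value at $x$ if the verifier accepts the
  assignment, and is undefined otherwise. (All answers are padded to a
  common length.) Completeness is preserved.

  Let $\xi\notin\mathcal L$, and let a $k_0$-no-signaling function $F$
  lose $\mkG$ with probability~$\eps$. Since $k_0>q$, we can query $y$
  together with all its points. Except with probability $q\eps$, the
  answer to $y$ is accepted and agrees with $F$ on all of them. The
  restriction of $F$ to $\cV$ is therefore rejected with probability at
  most $q\eps$. Lemma~\ref{lem:base} gives
  $v_{k_0}(\mkG)\le1-\eps_0$ with $\eps_0=\Omega(d^{-4})$.

  Now let $\mkG_\xi:=\mkG^m$, and apply Theorem~\ref{thm:pr} with
  \begin{align*}
    m:=\Bigl\lceil\frac{32}{\eps_0^2}\ln\frac2\eta\Bigr\rceil,\qquad
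    M:=\Bigl\lceil\frac{196}{\eps_0^2\eta^2}\Bigr\rceil,\qquad
    k:=(k_0+m)M^3.
  \end{align*}
  Both terms of the bound are at most $\eta/2$, and $k$ is polynomial in
  $d/\eta$. All costs are $m$ times those in Lemma~\ref{lem:base}. Since
  $b=O(T^{2/d})$, replacing $d$ by a suitable constant multiple gives
  the bounds in the theorem.
\end{proof}

\begin{proof}[Proof (of Corollary~\ref{cor:mip})]
  Take $c<1/C$ and apply Theorem~\ref{thm:main} with
  $d:=\lfloor k^c\rfloor$, $T=O(n^d)$, and $\eta=\frac12$. The verifier
  runs in polynomial time, and for large $n$ the locality is at
  most~$k$. The finitely many shorter inputs are decided directly.

  The verifier picks an ordered pair of distinct provers uniformly, and
  plays $\mkG_\xi$ with them. The others receive a fixed question. A
  no-signaling strategy defines a $k$-no-signaling function as follows.
  Given a set of at most $k$ questions, send them to distinct provers
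  chosen uniformly at random, and record the answers. Because the
  strategy is no-signaling, these distributions are consistent. The
  function wins $\mkG_\xi$ with the acceptance probability of the
  provers. This proves the first statement.

  For the second, let $l:=\lfloor\log_2n\rfloor$ and
  $k':=\lfloor\sqrt{k/l}\rfloor$, which tends to infinity. Run the above
  system with $k'$ provers independently on $k'l$ disjoint groups of
  provers, and accept if all runs accept. Conditioned on the questions
  and answers of the earlier groups, the strategy of each group is
  no-signaling. The soundness error is thus at most
  $2^{-k'l}=n^{-\omega(1)}$, and we can take
  $e(n):=\lfloor k'^{\,c}\rfloor$.

  For the third statement, let $e(n)$ be the exponent in either case.
  Consider the language of the inputs of length $n$ which a universal
  machine accepts within $n^{\lfloor e(n)/2\rfloor}$ steps. It lies in
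  $\TIME(n^{e(n)})$, and hence by assumption in $\SPACE(n^a)$ for some
  $a\ge1$. Since $e$ tends to infinity, every language in $\mathrm P$
  reduces to it on all long inputs by prepending a fixed program.
\end{proof}

\appendix
\section{The Additive Term}\label{app:additive}

We show that at a fixed locality the value of a repeated game need not
tend to zero. This is the phenomenon found in \cite{HY19} for three
players.

Let $\mkG$ be the CHSH game: $x$ and $y$ are uniform bits, and
$\rho_{xy}(b)=b\oplus(x\land y)$. It has four questions in total, so
$v_4(\mkG)$ is its classical value~$\frac34$. We claim that for all $m$
and all $K\ge2$,
\begin{align*}
  v_K(\mkG^m)\ge\binom K2^{-1}.
\end{align*}
Given a set of at most $K$ questions of $\mkG^m$, select at most one
pair from it, in such a way that each pair is selected with probability
$\binom K2^{-1}$. If the selected pair has the form $\{x^m,y^m\}$,
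answer it with uniform strings subject to $a_i\oplus b_i=x_i\land y_i$
for all~$i$. All other answers are uniform and independent.

If one question of the selected pair is dropped, the remaining answers
are uniform and independent, just as if no pair had been selected. The
distributions are therefore consistent. The game is won whenever the
verifier's pair is selected.

\begin{thebibliography}{99}
\bibitem{BHHRRS08} B.~Barak, M.~Hardt, I.~Haviv, A.~Rao, O.~Regev, and
  D.~Steurer. Rounding parallel repetitions of unique games. FOCS 2008.
\bibitem{BF90} D.~Beaver and J.~Feigenbaum. Hiding instances in
  multioracle queries. STACS 1990.
\bibitem{BS08} E.~Ben-Sasson and M.~Sudan. Short PCPs with polylog query
  complexity. \emph{SIAM J.~Comput.} 38, 2008.
\bibitem{BFS14} H.~Buhrman, S.~Fehr, and C.~Schaffner. On the parallel
  repetition of multi-player games: the no-signaling case.
  arXiv:1312.7455.
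\bibitem{CMS19} A.~Chiesa, P.~Manohar, and I.~Shinkar. Probabilistic
  checking against non-signaling strategies from linearity testing. ITCS
  2019.
\bibitem{DS14} I.~Dinur and D.~Steurer. Analytical approach to parallel
  repetition. STOC 2014.
\bibitem{FK97} U.~Feige and J.~Kilian. Making games short. STOC 1997.
\bibitem{HK20} D.~Holden and Y.~T. Kalai. Non-signaling proofs with
  $O(\sqrt{\log n})$ provers are in PSPACE. STOC 2020. arXiv:1910.02590.
\bibitem{Hol09} T.~Holenstein. Parallel repetition: simplifications and
  the no-signaling case. \emph{Theory of Computing} 5, 2009.
  arXiv:cs/0607139.
\bibitem{HY19} J.~Holmgren and L.~Yang. The parallel repetition of
  non-signaling games: counterexamples and dichotomy. STOC 2019.
\bibitem{Ito10} T.~Ito. Polynomial-space approximation of no-signaling
  provers. ICALP 2010. arXiv:0908.2363.
\bibitem{IKM09} T.~Ito, H.~Kobayashi, and K.~Matsumoto. Oracularization
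  and two-prover one-round interactive proofs against nonlocal
  strategies. CCC 2009.
\bibitem{JKS20} M.~M. Jahanara, S.~Koroth, and I.~Shinkar. Toward
  probabilistic checking against non-signaling strategies with constant
  locality. arXiv:2009.04892.
\bibitem{KRR14} Y.~T. Kalai, R.~Raz, and R.~D. Rothblum. How to delegate
  computations: the power of no-signaling proofs. STOC 2014.
\bibitem{KT02} J.~Kleinberg and \'E.~Tardos. Approximation algorithms
  for classification problems with pairwise relationships: metric
  labeling and Markov random fields. \emph{J.~ACM} 49, 2002.
\bibitem{LW16} C.~Lancien and A.~Winter. Parallel repetition and
  concentration for (sub-)no-signalling games via a flexible constrained
  de Finetti reduction. \emph{Chicago J.~Theor.~Comput.~Sci.}, 2016.
\bibitem{Rao11} A.~Rao. Parallel repetition in projection games and a
  concentration bound. \emph{SIAM J.~Comput.} 40, 2011.
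\bibitem{Raz98} R.~Raz. A parallel repetition theorem. \emph{SIAM
    J.~Comput.} 27, 1998.
\bibitem{RS96} R.~Rubinfeld and M.~Sudan. Robust characterizations of
  polynomials with applications to program testing. \emph{SIAM
    J.~Comput.} 25, 1996.
\bibitem{Wil25} R.~Williams. Simulating time with square-root space.
  STOC 2025.
\end{thebibliography}
\end{document}
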